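\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\err}{Err}
\DeclareMathOperator{\trim}{Trim}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\score}{score}
\newcommand{\E}{\mathbf{E}}
\newcommand{\prob}{\mathbf{Pr}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}

\begin{document}
\title{Sample-Optimal Fourier Sampling in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $O(k\log N)$ uniformly random Fourier samples suffice for $\ell_\infty/\ell_2$, and hence $\ell_2/\ell_2$, sparse recovery over every finite abelian group of order $N$. The implied constant is absolute, whereas the previous bounds in dimension $d$ were $d^{O(d)}k\log N$ and $O(k\log k\log N)$. The algorithm is not told the noise level, and takes $O(N\log^2N)$ time at polynomial signal to noise ratio. For failure probability $\delta$ it uses $O(\min\{N,k\log(N/\delta)\})$ samples. We prove that this is optimal for $\ell_\infty/\ell_2$ recovery for all $k$, even among adaptive algorithms.

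For constant $\delta$ we attain the same sample bound in time $\poly(k,\log N)$ with adaptive samples, and in time $k^{O(\log\log k)}\poly(\log N)$ with non-adaptive samples.
\end{abstract}

\section{Introduction}

Many signals are well approximated by a few of their Fourier coefficients, and such signals can be reconstructed from a small number of samples. In applications such as medical imaging the samples are the expensive resource and the signals are multidimensional. It is therefore natural to ask how many samples are needed, and whether the answer depends on the dimension.

Let $x$ be a signal indexed by $G=\Z_{n_1}\times\dots\times\Z_{n_d}$, let $N=|G|$, and let $\err_k(x)$ be the $\ell_2$ distance from $x$ to the nearest $k$-sparse vector. Given samples of $\widehat x$, a randomized algorithm must output $\tilde x$ with $\|x-\tilde x\|_2\le C\err_k(x)$ (the $\ell_2/\ell_2$ guarantee), or with $\|x-\tilde x\|_\infty\le\err_k(x)/\sqrt k$ (the stronger $\ell_\infty/\ell_2$ guarantee). The problem has been approached from two directions.
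\begin{itemize}
\item \emph{Compressive sensing:} The restricted isometry property yields $\ell_2/\ell_2$ recovery with constant probability. Improving on \cite{HR}, Burstein, Iosevich and Krause \cite{BIK} established this property for $O(k\log k\log(N/k))$ random samples. The factor $\log k$ cannot in general be avoided on this route \cite{BLLMR}. Cand\`es and Plan \cite{CP} use $O(k\log N)$ samples, but their approximation factor is polylogarithmic.
\item \emph{Sparse Fourier Transform:} Indyk and Kapralov \cite{IK} used $d^{O(d)}k\log N$ samples. For constant $d$ and $k\le N^{1-\Omega(1)}$ this matches the $\Omega(k\log(N/k))$ lower bound of \cite{DIPW,PW}. Sublinear time versions followed \cite{K16,K17}. Nakos, Song and Wang \cite{NSW} replaced the factor $d^{O(d)}$ by $\log k$. Recently Cheraghchi and Lyu \cite{CL} reached that bound in time $\poly(k,\log N)$.
\end{itemize}
The table below compares these results. Better bounds are available for special groups such as the Boolean cube (see e.g.\ \cite{AZKK}). In general, however, each known bound loses a factor that grows with $d$ or with $k$.

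\begin{figure}[h]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Time & Samples & Domain\\
\hline\hline
\cite{IK} & $N\log^3N$ & $d^{O(d)}k\log N$ & $\Z_{2^a}^d$\\
\cite{K16} & $2^{O(d^2)}k\log^{d+3}N$ & $2^{O(d^2)}k\log N\log\log N$ & $\Z_{2^a}^d$\\
\cite{K17} & $k\log^{O(1)}N$ & $k\log N$ & $\Z_{2^a}$\\
\cite{NSW} & $N\log^3N\log k$ & $k\log k\log N$ & any $G$\\
\cite{BIK} & $\poly(N)$ & $k\log k\log(N/k)$ & any $G$\\
\cite{CL} & $\poly(k,\log N)$ & $k\log k\log N$ & $\Z_{b^a}^d$, $b=O(1)$\\
\hline
Theorem~\ref{thm:main} & $N\log^2N$ & $k\log N$ & any $G$\\
Theorem~\ref{thm:sub} & $k^{O(\log\log k)}\poly(\log N)$ & $k\log N$ & any $G$\\
Theorem~\ref{thm:sub} & $\poly(k,\log N)$ & $k\log N$, adaptive & any $G$\\
\hline
\end{tabular}
\caption{Algorithms for $\ell_2/\ell_2$ recovery of worst case signals, with constant approximation factor, constant success probability and polynomial signal to noise ratio. Absolute constants are omitted.}
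\end{figure}

\paragraph{Our results} We remove both factors. For every $G$, every $x$ and every $\zeta\in(0,1/2]$, our algorithm reads $O(k\log(N/\delta))$ uniformly random entries of $\widehat x$. With probability $1-\delta$ it returns an $O(k)$-sparse $\tilde x$ such that
\begin{equation}\label{eq:goal}
\|x-\tilde x\|_\infty\le\max\big\{\err_k(x)/\sqrt k,\ \zeta\|x\|_2\big\}.
\end{equation}
The precision $\zeta$ affects only the running time, which is $O(N\log N\log(1/\zeta))$. Unlike those of \cite{IK,NSW}, the algorithm needs no estimate of $\err_k(x)$. It works for every unitary transform with entries of magnitude $O(1/\sqrt N)$. It also gives a $(1+\epsilon)$-approximation in the $\ell_2/\ell_2$ sense from $O(\frac k\epsilon\log(N/\delta))$ samples.

We prove that \eqref{eq:goal} requires $\Omega(\min\{N,k\log(N/\delta)\})$ samples when $\zeta$ is small, even if they are chosen adaptively. This determines the sample complexity of $\ell_\infty/\ell_2$ Fourier recovery up to an absolute constant.

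Finally, we give two decoders that keep the optimal sample bound and whose running time is polylogarithmic in $N$. They address the questions, raised in \cite{CL}, of removing the factor $\log k$ and of handling groups with large prime factors. One is polynomial in $k$ but adaptive. The other is non-adaptive but slightly superpolynomial in $k$. We do not know whether a single sample-optimal algorithm can be both non-adaptive and polynomial in $k$ and $\log N$.

\paragraph{Our techniques} As in \cite{IK}, we recover coefficients in decreasing order of magnitude, halving a threshold $\nu$ in each round, and we keep the approximation $\chi$ supported on a fixed set $S$ of large coefficients. The samples are scheduled as in \cite{CL}. One reusable set serves to fit values on subsets of $S$. Locations are found from fresh samples, whose number is proportional to $\|x-\chi\|_2^2/\nu^2$. These ratios sum to $O(k)$, because each coefficient contributes a geometric series. (Drawing samples only as needed also appears in \cite{SBA}.) The factor $\log k$ in \cite{CL} comes from the tree search used for location. With an exhaustive search in its place, their schedule already leads to $O(k\log N)$ samples if the noise level is supplied and constant success probability suffices. This observation is not among their main theorems, and it is our starting point.

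Two further ingredients are needed. The first handles high probability and unknown noise. The Fourier transform of the tail of $x$ may be concentrated on points that we never see, so $\|x-\chi\|_2$ cannot be estimated. We show that the norm of the transform of $x-\chi$, after its largest $\Theta(1/k)$ fraction of entries is deleted, can be bounded from the data for all $\chi$ supported on $S$ at once. This trimmed norm determines the cost of location. Values are fitted by a trimmed gradient step, as in robust regression \cite{BJK}, and the algorithm stops by a rule of Lepski's type \cite{Lep}.

The second ingredient is a tree search with $O(k)$ samples per level, rather than $O(k\log k)$. The tree goes back to \cite{GL,KM,AGS}. Error-tolerant node potentials, and multiscale tests based on the average magnitude of a bucket, are used in \cite{CL}, where each of $\log k$ scales has the same cost. Our adaptive test uses importance sampling to make the costs of the scales decrease geometrically. Our non-adaptive test needs only one scale. It extends Rackoff's proof of the Goldreich--Levin theorem (see \cite{Gol}) by guessing approximate phases.

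\paragraph{Organization} Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:est} introduces our estimators. The algorithm is stated in Section~\ref{sec:alg}. Its main lemmas are proved in Section~\ref{sec:lemmas} and assembled in Section~\ref{sec:main}. Sections~\ref{sec:sub} and~\ref{sec:lb} contain the sublinear time decoders and the lower bound. Routine proofs are deferred to Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

Let $A\in\CC^{N\times N}$ satisfy $A^*A=NI$ and $|A_{tj}|\le K$, where $K\ge1$. A \emph{sample} is an entry of $Ax$. In the \emph{Fourier case}, $A_{tj}=\phi_j(t):=\exp(-2\pi\mathbf{i}\sum_cj_ct_c/n_c)$ for $t,j\in G$, where all $n_c\ge2$. Then $K=1$ and $Ax=\sqrt N\widehat x$. For a uniformly random row $t$ we have
\begin{equation}\label{eq:inv}
z_j=\E_t\big[\ov{A_{tj}}(Az)_t\big]\quad\text{and}\quad\|z\|_2^2=\E_t|(Az)_t|^2 .
\end{equation}
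Running times count exact arithmetic operations.

We write $v_L$ for the vector that agrees with $v$ on $L$ and vanishes on the complement $\bar L$. The vector $\trim_q(v)$ is obtained by zeroing the $q$ entries of $v$ of largest magnitude, so that $\|\trim_q(v)\|_2=\err_q(v)$. Clearly
\begin{equation}\label{eq:tri}
\err_{q+q'}(v\pm v')\le\err_q(v)+\err_{q'}(v')\qquad(q,q'\ge0).
\end{equation}
The map $\clip_\tau$ replaces each entry $a$ with $|a|>\tau$ by $\tau a/|a|$.

Let $\mu=\err_k(x)/\sqrt k$, and let $S$ index the $2k$ largest entries of $x$. Then $\|x_{\bar S}\|_\infty\le\mu$ and $\|x_{\bar S}\|_2\le\sqrt k\mu$. Both $\mu$ and $S$ appear only in the analysis. For $\delta\in(0,1/4]$ we set
\[
\Lambda=\lceil2^{22}K^2k\rceil,\qquad q=\lceil31\ln(16N^2/\delta)\rceil,\qquad m=4q\Lambda,\qquad\beta=K\sqrt{k/\Lambda}\le2^{-11}.
\]
The constants are not optimized. We assume $9q\Lambda\le N$, since otherwise we can read all of $Ax$ and return $x_S$.

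We use the following standard inequalities.
\begin{description}
\item[Chernoff.] Let $X$ be a sum of independent $[0,1]$-valued variables with $\E X\le a$. Then $\prob[X\ge2a]\le e^{-a/3}$ and $\prob[X\le\E X/2]\le e^{-\E X/8}$.
\item[Bernstein.] Consider $n$ i.i.d.\ real variables that have variance at most $v$ and lie within $M$ of their mean. Their average deviates from the mean by more than $a$ with probability at most $2\exp(-na^2/(2v+2Ma/3))$.
\item[Matrix Chernoff \cite{Tropp}.] Let $X$ be a sum of independent positive semidefinite $s\times s$ matrices of norm at most $R$, with $\E X=I$. Then $\prob[\|X-I\|>a]\le2se^{-a^2/(3R)}$ for $0<a<1$.
\end{description}

\section{Estimators and their properties}\label{sec:est}

For a list $\Omega$ of $m$ independent uniformly random rows, let $A_\Omega$ be the matrix formed by these rows. We call $\Phi=A_\Omega/\sqrt m$ a \emph{sampling matrix}. The \emph{trimmed norm} of $z$ is
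\[
V(z)=\err_{\lfloor N/\Lambda\rfloor}(Az)/\sqrt N .
\]
For a fixed $z$, the observable quantity $\err_q(\Phi z)$ lies between $V(z)$ and $\|z\|_2$, up to constants.

\begin{lemma}\label{lm:trim}
Fix $z\in\CC^N$ and let $\Phi$ be a sampling matrix. Then
\begin{enumerate}
\item $\err_q(\Phi z)\le\sqrt2\|z\|_2$ with probability at least $1-e^{-q/6}$;
\item $\err_q(\Phi z)\ge V(z)/2$ with probability at least $1-e^{-q/2}$.
\end{enumerate}
\end{lemma}

We estimate coordinates by clipped means. For an integer $B\ge1$ and $\nu>0$, the procedure $\textsc{Estimate}(z,B,\nu)$ takes $qB$ independent uniformly random rows $t_a$ and returns the vector with entries
\[
\frac1{qB}\sum_{a=1}^{qB}\ov{A_{t_aj}}\,g_{t_a},\qquad\text{where } g=\clip_{B\nu/K}(Az).
\]
For $B=0$ it takes no samples and returns $0$.

\begin{lemma}\label{lm:est}
Every $z$ satisfies $\|z\|_\infty\le KV(z)+\beta\|z\|_2/\sqrt k$. Suppose further that
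\[
V(z)\le10\sigma,\qquad\|z\|_2\le48\sqrt k\,\nu,\qquad B:=\lfloor(20K\sigma/\nu)^2\rfloor\le\Lambda .
\]
If $B=0$, then $\|z\|_\infty\le\nu$. If $B\ge1$, then
\begin{enumerate}
\item $K^2\E_t|g_t|^2\le\frac32B\nu^2$, and $|\E_t[\ov{A_{tj}}g_t]-z_j|\le\frac38\nu$ for all $j$;
\item $\|\textsc{Estimate}(z,B,\nu)-z\|_\infty\le\nu$ with probability at least $1-4Ne^{-q/31}$.
\end{enumerate}
\end{lemma}
Both lemmas are proved in Appendix~\ref{app}.

\section{The algorithm}\label{sec:alg}

Algorithm~\ref{alg} takes all of its $9q\Lambda$ samples at the start. Two sampling matrices $\Phi_1,\Phi_2$ are reused in every round. A third list of rows is consumed in order, and each of its entries is used at most once. Samples of a residual $x-\chi$ are obtained by subtracting $A\chi$ from the stored samples. In particular, the algorithm can compute
\[
\sigma(\chi)=\max_{i\in\{1,2\}}\err_q\big(\Phi_i(x-\chi)\big).
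\]

\begin{algorithm}[H]
\caption{Sparse Fourier Transform with $T$ rounds}\label{alg}
\begin{algorithmic}[1]
\State Draw independently $\Phi_1$, $\Phi_2$ and a list $\Omega_3$ of $q\Lambda$ independent uniformly random rows
\State $\chi\gets0$,\quad $\tilde x\gets0$,\quad $\nu_0\gets10K\sigma(0)$
\State \textbf{if} $\nu_0=0$ \textbf{then return} $\tilde x$
\For{$\ell=1,\dots,T$}
\State $\nu_\ell\gets2^{-\ell}\nu_0$,\quad $B_\ell\gets\lfloor(20K\sigma(\chi)/\nu_\ell)^2\rfloor$
\State \textbf{if} $B_1+\dots+B_\ell>\Lambda$ \textbf{then return} $\tilde x$\label{l:budget}
\State $u\gets\chi+\textsc{Estimate}(x-\chi,B_\ell,\nu_\ell)$\Comment{Uses the next $qB_\ell$ rows of $\Omega_3$}\label{l:est}
\State $L\gets\{j:|u_j|>2\nu_\ell\}$
\State \textbf{if} $|L|>2k$ or $\|u_L-\tilde x\|_\infty>9\nu_\ell$ \textbf{then return} $\tilde x$\label{l:check}
\State $\tilde x\gets u_L$
\State $\chi\gets\big(\chi+\Phi_1^*\trim_q(\Phi_1(x-\chi))\big)_L$\label{l:fit}
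\EndFor
\State \textbf{return} $\tilde x$
\end{algorithmic}
\end{algorithm}

The algorithm maintains two approximations, for the following reason. The vector $\tilde x$ is accurate to $O(\nu_\ell)$ in each coordinate, but its squared error may be of order $k\nu_\ell^2$ in every round. Estimating $x-\tilde x$ would then cost $k\log N$ samples each time. The error of $\chi$ is instead governed by the coefficients that have not yet been located. A coefficient therefore contributes significantly to $B_\ell$ only in the few rounds in which $\nu_\ell$ is close to its magnitude.

Once $\nu_\ell$ drops below the unknown level $\mu$, the estimates may be wrong. Line~\ref{l:check} ensures that all of these later rounds together move $\tilde x$ by only $O(\mu)$.

\section{Good samples and main technical lemmas}\label{sec:lemmas}

Let $\chi^*$ minimize $\err_q(\Phi_1(x-\chi))$ over vectors $\chi$ supported on $S$, with ties broken by a fixed rule. The minimum exists because it is the least of finitely many least squares values. Note that $\chi^*$ is independent of $\Phi_2$. We write $\Phi_{i,S}$ for the submatrix of $\Phi_i$ with columns in $S$.

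\begin{definition}
The pair $(\Phi_1,\Phi_2)$ is \emph{good} if
\begin{description}
\item[(G1)] $\|\Phi_{i,S}^*\Phi_{i,S}-I\|\le1/8$ for $i=1,2$;
\item[(G2)] $\err_q(\Phi_ix_{\bar S})\le\sqrt2\|x_{\bar S}\|_2$ for $i=1,2$;
\item[(G3)] $V(x-\chi^*)\le2\err_q(\Phi_2(x-\chi^*))$.
\end{description}
\end{definition}

\begin{lemma}\label{lm:good}
The pair $(\Phi_1,\Phi_2)$ is good with probability at least $1-\delta/4$.
\end{lemma}
\begin{proof}
Apply the matrix Chernoff bound with $R=2kK^2/m=\beta^2/(2q)$. It shows that (G1) fails with probability at most $4Ne^{-q}$. By Lemma~\ref{lm:trim}, (G2) fails with probability at most $2e^{-q/6}$. By the same lemma, applied conditionally on $\Phi_1$, (G3) fails with probability at most $e^{-q/2}$. The sum is at most $7Ne^{-q/6}\le\delta/4$.
\end{proof}

Any $2q$ rows of $\Phi_{i,S}$ form a matrix of Frobenius norm at most $\sqrt{4qkK^2/m}=\beta$. Hence
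\begin{equation}\label{eq:flat}
\|(\Phi_i^*p)_S\|_2\le\beta\|p\|_2\quad\text{for every $2q$-sparse }p\in\CC^m .
\end{equation}
Since $\sqrt{7/8}-\beta\ge0.9$, the same bound and (G1) give
\begin{equation}\label{eq:embed}
0.9\|v\|_2\le\err_{2q}(\Phi_iv)\le\|\Phi_iv\|_2\le1.1\|v\|_2\quad\text{whenever }\supp v\subseteq S .
\end{equation}

The next two lemmas hold for all $\chi$ supported on $S$. They therefore apply to vectors computed from $\Phi_1$ and $\Phi_2$ themselves.

\begin{lemma}\label{lm:cert}
Suppose that the pair is good. Then
\begin{enumerate}
\item $\sigma(\chi)\le2\|x-\chi\|_2$ and $V(x-\chi)\le10\sigma(\chi)$ for every $\chi$ supported on $S$;
\item $\|x\|_2\le3\sqrt k\max\{\nu_0,\mu\}$ and $\|x\|_\infty\le2\max\{\nu_0,\mu\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z=x-\chi$ and $\sigma=\sigma(\chi)$, and note that $z_{\bar S}=x_{\bar S}$. By \eqref{eq:tri}, \eqref{eq:embed} and (G2),
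\[
\sigma\le1.1\|z_S\|_2+\sqrt2\|z_{\bar S}\|_2\le2\|z\|_2 .
\]
By \eqref{eq:embed}, \eqref{eq:tri} and the minimality of $\chi^*$,
\[
0.9\|\chi-\chi^*\|_2\le\err_{2q}(\Phi_1(\chi-\chi^*))\le\err_q(\Phi_1z)+\err_q(\Phi_1(x-\chi^*))\le2\sigma .
\]
So $\|\chi-\chi^*\|_2\le2.25\sigma$, and therefore $\err_q(\Phi_2(x-\chi^*))\le\sigma+1.1\cdot2.25\sigma\le3.5\sigma$. Now (G3) and \eqref{eq:tri} give
\[
V(z)\le V(x-\chi^*)+\|\chi-\chi^*\|_2\le7\sigma+2.25\sigma\le10\sigma .
\]

For the second claim, $0.9\|x_S\|_2\le\err_{2q}(\Phi_1x_S)\le\sigma(0)+\sqrt{2k}\,\mu$. It follows that
\[
\|x\|_2\le2\sigma(0)+2.6\sqrt k\mu\le0.2\nu_0+2.6\sqrt k\mu .
\]
Finally, $KV(x)\le\nu_0$ by the first claim, so Lemma~\ref{lm:est} gives $\|x\|_\infty\le\nu_0+3\beta\max\{\nu_0,\mu\}$.
\end{proof}

\begin{lemma}\label{lm:fit}
Suppose that the pair is good, $\supp\chi\subseteq S$ and $L\subseteq S$. Then the vector $\chi'$ produced by line~\ref{l:fit} satisfies
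\[
\|x-\chi'\|_2\le\tfrac14\|x-\chi\|_2+3\|x_{\bar L}\|_2 .
\]
\end{lemma}
\begin{proof}
Let $z=x-\chi$, $r=\trim_q(\Phi_1z)$ and $e=\trim_q(\Phi_1x_{\bar S})$. Each of $r$ and $\Phi_1z_S+e$ differs from $\Phi_1z$ in at most $q$ positions. Each has norm at most $2\|z\|_2$, as in the previous proof. Thus $r=\Phi_1z_S+e+p$, where $p$ is $2q$-sparse and $\|p\|_2\le4\|z\|_2$. By (G1), (G2) and \eqref{eq:flat},
\[
\|(\Phi_1^*r-z)_S\|_2\le\tfrac18\|z\|_2+1.1\sqrt2\|x_{\bar S}\|_2+4\beta\|z\|_2\le\tfrac14\|z\|_2+2\|x_{\bar L}\|_2 .
\]
The claim follows from the identity $x-\chi'=x_{\bar L}+(z-\Phi_1^*r)_L$.
\end{proof}

\section{Main result}\label{sec:main}

Let $\ell^*$ be the largest $\ell\in\{0,\dots,T\}$ with $\nu_\ell\ge\mu$, or $0$ if there is none. Let $\chi^{(\ell)}$ be the value of $\chi$ after round $\ell$. We call round $\ell$ \emph{accurate} if it reaches line~\ref{l:est} and $\|u-x\|_\infty\le\nu_\ell$. We first show that accurate rounds cannot exhaust $\Omega_3$, using the charging argument of \cite{CL}. We then show that all rounds up to $\ell^*$ are likely to be accurate.

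\begin{lemma}\label{lm:budget}
Suppose that the pair is good, $\nu_0>0$, $1\le\ell\le\ell^*$, and rounds $1,\dots,\ell-1$ are accurate. Then round $\ell$ reaches line~\ref{l:est}, and the hypotheses of Lemma~\ref{lm:est} hold for $z=x-\chi^{(\ell-1)}$, $\sigma=\sigma(\chi^{(\ell-1)})$ and $\nu=\nu_\ell$. If round $\ell$ is accurate as well, it runs to completion and leaves $\|x-\tilde x\|_\infty\le3\nu_\ell$.
\end{lemma}
\begin{proof}
In an accurate round $i\le\ell^*$, every $j\in L$ has $|x_j|>\nu_i\ge\mu$, so $L\subseteq S$. Every $j\notin L$ has $|x_j|\le3\nu_i$, so $\|x-u_L\|_\infty\le3\nu_i$. Initially $\|x-\tilde x\|_\infty\le3\nu_0$ by Lemma~\ref{lm:cert}. By induction, $\|u_L-\tilde x\|_\infty\le3\nu_i+3\nu_{i-1}=9\nu_i$ in each of the accurate rounds under consideration. These rounds therefore pass line~\ref{l:check} and keep $\chi$ supported on $S$.

It remains to bound the residuals. Put
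\[
d_i=\|x-\chi^{(i)}\|_2/\nu_i,\qquad h_i^2=\nu_i^{-2}\sum_{j:|x_j|\le3\nu_i}|x_j|^2 .
\]
Each of the $k$ largest coefficients contributes at most $9(1+\frac14+\frac1{16}+\cdots)=12$ to $\sum_{i\le\ell^*}h_i^2$. The others together contribute at most $k\mu^2\sum_{i\le\ell^*}\nu_i^{-2}\le\frac43k$. Hence $\sum_{i\le\ell^*}h_i^2\le14k$.

We have $d_0\le3\sqrt k$ by Lemma~\ref{lm:cert}, and $d_i\le\frac12d_{i-1}+3h_i$ for $1\le i<\ell$ by Lemma~\ref{lm:fit}. By the triangle inequality, the Euclidean norm $\Delta$ of $(d_0,\dots,d_{\ell-1})$ satisfies $\Delta\le\Delta/2+\sqrt{9k+9\cdot14k}$. So $\Delta\le24\sqrt k$. In particular $\|x-\chi^{(\ell-1)}\|_2\le48\sqrt k\nu_\ell$. By Lemma~\ref{lm:cert},
\[
\sum_{i=1}^{\ell}B_i\le\sum_{i=1}^{\ell}(80Kd_{i-1})^2\le6400\cdot576K^2k\le\Lambda ,
\]
so round $\ell$ passes line~\ref{l:budget}. The same lemma gives $V(z)\le10\sigma$.
\end{proof}

\begin{lemma}\label{lm:success}
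With probability at least $1-\delta/2$ the pair is good and, unless $\nu_0=0$, rounds $1,\dots,\ell^*$ are all accurate.
\end{lemma}
\begin{proof}
Condition on a good pair with $\nu_0>0$. By Lemmas~\ref{lm:budget} and~\ref{lm:est}, the first inaccurate round $\ell\le\ell^*$, if there is one, calls \textsc{Estimate} with $B_\ell\ge1$. Line~\ref{l:budget} allows at most $\Lambda$ such calls. The arguments of a call are determined by the pair and by the rows of $\Omega_3$ already consumed. Given these, the unread rows are independent and uniform. So for each $a\le\Lambda$, the probability that the $a$-th such call causes the first inaccuracy among rounds $1,\dots,\ell^*$ is at most $4Ne^{-q/31}$. The total is at most $4N^2e^{-q/31}\le\delta/4$. Lemma~\ref{lm:good} accounts for another $\delta/4$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A^*A=NI$ and $|A_{tj}|\le K$. Let $1\le k\le N$, $\delta\in(0,1/4]$ and $\zeta\in(0,1/2]$. There is a non-adaptive algorithm that reads $O(\min\{N,K^2k\log(N/\delta)\})$ entries of $Ax$ and, for every $x\in\CC^N$, returns an $O(k)$-sparse $\tilde x$ that satisfies \eqref{eq:goal} with probability at least $1-\delta$. Its cost is dominated by $O(\log(K/\zeta))$ multiplications by $A$ and $A^*$. In the Fourier case this is $O(N\log N\log(1/\zeta))$ time. All implied constants are absolute.
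\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg} with $T=\lceil\log_2(60K/\zeta)\rceil$ and assume the event of Lemma~\ref{lm:success}. If $\nu_0=0$, the error is at most $2\mu$ by Lemma~\ref{lm:cert}. Suppose that $\nu_0>0$.

If $\ell^*=T$, the error is at most $3\nu_T\le60K2^{-T}\|x\|_2\le\zeta\|x\|_2$. Otherwise $\nu_{\ell^*}<2\mu$. The error after round $\ell^*$ is then at most $6\mu$, by Lemma~\ref{lm:budget} if $\ell^*\ge1$ and by Lemma~\ref{lm:cert} if $\ell^*=0$. Whatever happens afterwards, line~\ref{l:check} limits the total movement of $\tilde x$ to $9\sum_{\ell>\ell^*}\nu_\ell\le18\mu$. In all cases
\[
\|x-\tilde x\|_\infty\le\max\{24\mu,\zeta\|x\|_2\}.
\]
Running the algorithm with $576k$ in place of $k$ gives \eqref{eq:goal}.

The number of samples is $9q\Lambda\le N$. A round takes $O(1)$ multiplications by $A$ or $A^*$ and $O(N)$ further operations. The Fourier transform over any $G$ can be computed in $O(N\log N)$ time.
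\end{proof}

\begin{remark}
If $\|x\|_\infty/\mu\le N^{O(1)}$, as is assumed in \cite{IK,NSW}, then a suitable $\zeta=N^{-O(1)}$ removes the second term of \eqref{eq:goal}. The time is then $O(N\log^2N)$. In general, the proof of Lemma~\ref{lm:success} also applies with $T=\infty$. The vectors $\tilde x$ converge, and their limit satisfies \eqref{eq:goal} with $\zeta=0$.
\end{remark}

\begin{corollary}\label{cor:l2}
In the Fourier case, for $\epsilon\in(0,1]$, one can compute from $O(\frac k\epsilon\log(N/\delta))$ non-adaptive samples a $2k$-sparse $x'$ such that $\|x-x'\|_2\le(1+\epsilon)\err_k(x)+\zeta\|x\|_2$ with probability at least $1-\delta$. The time is $O(N\log N\log(k/\zeta))$.
\end{corollary}
This follows by a standard reduction (see \cite{PW}), which is included in Appendix~\ref{app}.

\section{Recovery in sublinear time}\label{sec:sub}

This section concerns the Fourier case. Line~\ref{l:est} is the only step of Algorithm~\ref{alg} that has to examine all $N$ coordinates. We restrict it to a short list of candidates. We describe a search procedure that produces the list, and then give two tests to guide the search.

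\subsection{The search}

The search has $D=\sum_c\lceil\log_2n_c\rceil\le2\log_2N$ levels. For $c=1,\dots,d$ in turn, start from $W=1$ and repeatedly replace $W$ by $W'=\min\{2W,n_c\}$ until $W=n_c$. Each replacement creates a level. With the updated value of $W$, the group of this level is
\[
H=\Z_{n_1}\times\dots\times\Z_{n_{c-1}}\times\Z_W .
\]
We regard $H$ as a subset of $G$, using the representatives $0,\dots,W-1$ and appending zeros. The \emph{nodes} of the level are the characters of the group $H$. Level $0$ consists of a single root.

The \emph{node of} $j\in G$ is the character $\psi_j$ of $H$ with frequency $(j_1,\dots,j_{c-1},y)$, where $y$ is $Wj_c/n_c$ rounded to the nearest integer and reduced modulo $W$. For some $|\alpha|\le\frac1{2W}$ we have
\begin{equation}\label{eq:corr}
\big|\E_{h\in H}\,\phi_j(h)\ov{\psi_j(h)}\big|=\Big|\frac1W\sum_{h=0}^{W-1}e^{2\pi\mathbf{i}\alpha h}\Big|\ge\frac2\pi\ge\frac12 .
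\end{equation}
In the step from $W$ to $W'$, the \emph{children} of $(j_1,\dots,j_{c-1},y)$ are the nodes $(j_1,\dots,j_{c-1},y')$ such that $y'/W'$ is within circular distance $\frac1{2W}+\frac1{2W'}\le\frac3{2W'}$ of $y/W$. (For $W=1$ we take $y=0$.) A node has at most four children. The nodes of $j$ form a path from the root to $\phi_j$.

\begin{definition}
Let $Q\ge1$. A \emph{$Q$-test} for a level is a random function $e\ge0$ on its nodes such that
\[
\E\sum_\psi w_\psi e(\psi)\le\sum_\psi w_\psi+Q\quad\text{for all fixed weights }w_\psi\in[0,1].
\]
The test \emph{detects} $j$ if $\prob[e(\psi_j)\ge2^8]\ge0.9$.
\end{definition}

\begin{lemma}\label{lm:search}
Let $\eta\in(0,1)$, and suppose that independent $Q$-tests are given for the $D$ levels. With $O(Q(D/\eta)^3)$ evaluations of each test one can compute a list of size $O(Q(D/\eta)^3)$ with the following property. Any fixed $j$ that all the tests detect is in the list with probability at least $1-\eta$.
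\end{lemma}
\begin{proof}
Give the root weight $1$. At each level, consider all children of the retained nodes. Give a child $\psi$ the weight $\min\{1,w'_\psi(1+e(\psi))/16\}$, where $w'_\psi$ is the largest weight of a retained parent. Retain the $\lceil72Q(D/\eta)^3\rceil$ heaviest children. Output the nodes retained at the last level.

Let $w_i$ be the total weight at level $i$ before pruning. Then $\sum_\psi w'_\psi\le4w_{i-1}$, and $w'$ is independent of the test at level $i$. So $\E w_i\le(8\E w_{i-1}+Q)/16$, which gives $\E w_i\le Q$ by induction.

Let $e_i$ be the value of the $i$-th test at the node of $j$. Define $\omega_0=1$ and $\omega_i=\min\{1,\omega_{i-1}(1+e_i)/16\}$. We have $\E[4/\sqrt{1+e_i}]\le0.4+0.25$. Hence $\E\omega_i^{-1/2}\le1+0.65\,\E\omega_{i-1}^{-1/2}$, which gives $\E\omega_i^{-1/2}\le3$.

By Markov's inequality, with probability at least $1-\eta$ all levels satisfy $w_i\le2DQ/\eta$ and $\omega_i\ge(\eta/6D)^2$. The first bound implies that every node of weight at least $(\eta/6D)^2$ is retained. By induction on $i$, the node of $j$ then has weight at least $\omega_i$ and is retained.
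\end{proof}

Both of our tests are built from one statistic. A \emph{batch} consists of independent uniform $h_1,\dots,h_n\in H$ and a vector $v\in\CC^n$, which may depend on the $h_a$ in any way. We put
\[
\score(\psi)=\Big|\sum_av_a\ov{\psi(h_a)}\Big|^4\Big/\|v\|_2^4 ,
\]
and $\score(\psi)=0$ if $v=0$.

\begin{lemma}\label{lm:score}
For fixed weights $w_\psi\in[0,1]$ with sum $w$, we have $\E\sum_\psi w_\psi\score(\psi)\le4w+n^4$.
\end{lemma}
\begin{proof}
Let $\tilde w(h)=\sum_\psi w_\psi\ov{\psi(h)}$. Then $|\tilde w|\le w$ and $\E_h|\tilde w(h)|^2=\sum_\psi w_\psi^2\le w$. After scaling $v$ to unit norm,
\[
\sum_\psi w_\psi\score(\psi)=\sum_{a_1,\dots,a_4}v_{a_1}v_{a_2}\ov{v_{a_3}v_{a_4}}\;\tilde w(h_{a_1}+h_{a_2}-h_{a_3}-h_{a_4}),
\]
where the additions are in the group $H$. The quadruples that split into two equal pairs contribute at most $3w$. In every other quadruple some index occurs exactly once, so the argument of $\tilde w$ is uniform in $H$. By Cauchy--Schwarz, these quadruples contribute at most $(\sum|\tilde w(\cdot)|^2)^{1/2}$, where the sum ranges over them. This bound does not involve $v$. Its expectation is at most $n^2\sqrt w\le w+n^4$.
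\end{proof}

\subsection{A non-adaptive test}

\begin{lemma}\label{lm:nonadaptive}
Let $\kappa\ge1$ and $\eta\in(0,1/4]$. There is an algorithm that reads $O(\kappa\log N)$ non-adaptively chosen entries of $Az$, runs in time $(\kappa/\eta)^{O(\log\log(\kappa/\eta))}\poly(\log N)$, and outputs a list. For any fixed $z\neq0$ and $j$ with $|z_j|^2\ge\|z\|_2^2/\kappa$, the list contains $j$ with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
Let $f=Az$ and $M=\lceil2^{12}\kappa\rceil$. Let $r\ge4$ be the least integer with $(3/4)^r\le\eta/(2M)$. Choose $g_1,\dots,g_r\in G$ independently and uniformly. A \emph{guess} is a vector $\theta$ of $r$ roots of unity of order dividing $\lceil\pi\sqrt r\rceil$. For $t\in G$, let $Y_\theta(t)$ be the average of
\[
f\Big(t+\sum_lb_lg_l\Big)\prod_l\ov{\theta_l}^{\,b_l}
\]
over $M$ fresh independent uniform vectors $b\in\{0,1\}^r$.

At each level choose a uniform $t\in G$ and form a batch of size $n=2^{11}$ with $v_a=Y_\theta(t+h_a)$. Let $e=\score/4$. By Lemma~\ref{lm:score}, for fixed $g_1,\dots,g_r$ and $\theta$ these are independent $O(1)$-tests. Run Lemma~\ref{lm:search} with failure probability $\eta/2$ for every guess, and output the union of the lists. All guesses share the same $DnM=O(\kappa\log N)$ samples. There are $r^{O(r)}$ guesses, which gives the time bound.

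Consider the guess in which $\theta_l$ is the root nearest to $\phi_j(g_l)$, so that $|\theta_l-\phi_j(g_l)|\le1/\sqrt r$. The mean of $Y_\theta(t)$ over the vectors $b$ is
\[
\sum_iz_iF_i\phi_i(t),\qquad\text{where }F_i=\prod_l\frac{1+\phi_i(g_l)\ov{\theta_l}}2 .
\]
We have $|F_j|^2\ge(1-\frac1{4r})^r\ge\frac34$. For $i\ne j$, orthogonality of characters gives $|\E\,\phi_i(g_l)\ov{\theta_l}|\le1/\sqrt r\le\frac12$. The $l$-th factor of $|F_i|^2$ equals $\frac12+\frac12\operatorname{Re}(\phi_i(g_l)\ov{\theta_l})$, and the factors are independent. Thus $\E|F_i|^2\le(3/4)^r$. By Markov's inequality, with probability at least $1-\eta/2$,
\[
\sum_{i\ne j}|z_iF_i|^2\le\|z\|_2^2/M .
\]
Fix $g_1,\dots,g_r$ for which this holds. It remains to show that each test detects $j$.

Let $\xi=z_jF_j$ and write $v_a=\xi\phi_j(t+h_a)+\epsilon_a$. The point $t+h_a$ is uniform in $G$. The frequencies $i\ne j$ contribute at most $\|z\|_2^2/M$ to $\E|\epsilon_a|^2$, and so does the variance over the vectors $b$. Hence $\E|\epsilon_a|^2\le2\|z\|_2^2/M\le2^{-10}|\xi|^2$. It follows that $\|\epsilon\|_2\le\sqrt n|\xi|/8$ except with probability $1/16$. By \eqref{eq:corr} and Chebyshev's inequality, $|\sum_a\phi_j(h_a)\ov{\psi_j(h_a)}|\ge3n/8$ except with probability $64/n=1/32$. When both bounds hold,
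\[
\Big|\sum_av_a\ov{\psi_j(h_a)}\Big|\ge n|\xi|/4\quad\text{and}\quad\|v\|_2\le2\sqrt n|\xi| .
\]
So $e(\psi_j)\ge n^2/2^{14}=2^8$ with probability at least $29/32$.
\end{proof}

\subsection{An adaptive test}

\begin{lemma}\label{lm:adaptive}
Let $B$ be a power of two and $\eta\in(0,1)$. There is an adaptive algorithm that, for every $f:G\to\CC$, reads $O(B\log N)$ values of $f$, runs in time $\poly(B,\log N,1/\eta)$, and outputs a list. If $|f|\le B$ and $\E_t|f(t)|^2\le B$, then any fixed $j$ with $|\E_tf(t)\ov{\phi_j(t)}|\ge2$ is in the list with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:search} it suffices to construct, for each level, a $\poly(B)$-test that reads $O(B)$ values and detects $j$. For each \emph{scale} $s=0,\dots,\log_2B$ put
\[
f_s=\clip_{B2^{-s/2}}(f),\qquad p_s(u)=\min\Big\{1,\ 2^s\Big(\frac1B+\frac{|f(u)|^2}{B^2}\Big)\Big\},\qquad M_s=\lceil2^{18}B2^{-5s/4}\rceil .
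\]
Perform $64B$ independent trials. A trial chooses $t\in G$ and $h_0\in H$ uniformly and reads $f(t+h_0)$. Then, for each $s$, with probability $p_s(t+h_0)$ it opens a \emph{batch of scale $s$}. This batch has $M_s$ fresh offsets $h_a$ and values $v_a=f_s(t+h_a)$. Define
\[
e(\psi)=2^{-11}\sum_s2^{-3s/2}\sum_{\text{batches of scale }s}\score(\psi).
\]

The expected number of batches of scale $s$ is at most $64B\cdot2^{s+1}/B=2^{s+7}$. Since $\sum_s2^{7-s/2}<2^9$, Lemma~\ref{lm:score} shows that $e$ is an $M_0^4$-test. The expected total size of the batches is at most $Z=\sum_s2^{s+7}M_s=O(B)$. If their total size exceeds $20Z$, we do not read them and set $e=0$. This enforces the sample bound for every $f$. Under the hypotheses on $f$ it happens with probability at most $0.05$. It now suffices to show that, without this cutoff, $e(\psi_j)\ge2^8$ with probability at least $0.95$.

For $t\in G$ and a uniform $h\in H$, let
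\[
\rho_s(t)=\big|\E_hf_s(t+h)\ov{\psi_j(h)}\big|,\qquad\mathcal E_s(t)=\E_h|f_s(t+h)|^2,\qquad\bar p_s(t)=\E_h\,p_s(t+h).
\]
Note that $f_0=f$, and write $\rho=\rho_0$. By \eqref{eq:corr},
\[
\E_t\rho(t)\ge\big|\E_{t,h}f(t+h)\ov{\psi_j(h)\phi_j(t)}\big|=\big|\E_tf(t)\ov{\phi_j(t)}\big|\cdot\big|\E_h\phi_j(h)\ov{\psi_j(h)}\big|\ge1 .
\]
Call $t$ \emph{useful} if $\rho(t)\ge1/4$ and $\mathcal E_0(t)\le4B\rho(t)$. Since $\E_t\mathcal E_0(t)\le B$, the points that violate either one of these conditions contribute at most $1/4$ to $\E_t\rho(t)$. So the useful points contribute at least $1/2$.

Fix a useful $t$, and let $s=s(t)$ be the least scale with $\bar p_s\ge\rho/(4B)$. It exists because $\rho\le B$ and $\bar p_{\log_2B}=1$. We claim that
\begin{equation}\label{eq:snr}
\mathcal E_s/\rho_s^2\le16B4^{-s}.
\end{equation}
For $s=0$ this follows from usefulness. For $s\ge1$ we have $\bar p_s\le2\bar p_{s-1}<\rho/(2B)$. We combine this with three lower bounds on $p_s$.
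\begin{itemize}
\item Since $p_s\ge2^s/B$, we have $\rho>2^{s+1}$.
\item Since $p_s\ge2^s|f_s|^2/B^2$, we have $\mathcal E_s\le B2^{-s}\rho/2$.
\item Since $p_s=1$ wherever $f_s\ne f$, and $|f-f_s|\le B$, we have $\rho_s\ge\rho-B\bar p_s\ge\rho/2$.
\end{itemize}
Together these give $\mathcal E_s/\rho_s^2\le2B2^{-s}/\rho\le B4^{-s}$, which proves \eqref{eq:snr}.

Suppose that a batch of scale $s(t)$ is opened at $t$. By Chebyshev's inequality and \eqref{eq:snr}, we have $|\sum_av_a\ov{\psi_j(h_a)}|\ge M_s\rho_s/2$ except with probability $4\mathcal E_s/(M_s\rho_s^2)\le1/4$. By Markov's inequality, $\|v\|_2^2\le4M_s\mathcal E_s$ except with probability $1/4$. When both bounds hold,
\[
\score(\psi_j)\ge\Big(\frac{M_s\rho_s^2}{16\mathcal E_s}\Big)^2\ge2^{20}\,2^{3s/2},
\]
and this batch alone makes $e(\psi_j)\ge2^8$. A trial therefore succeeds with probability at least
\[
\tfrac12\,\E_t\big[\mathbf 1_{t\text{ useful}}\cdot\rho(t)/(4B)\big]\ge1/(16B).
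\]
All $64B$ trials fail with probability at most $e^{-4}<0.05$.
\end{proof}

\subsection{The decoders}

\begin{theorem}\label{thm:sub}
For every $G=\Z_{n_1}\times\dots\times\Z_{n_d}$, guarantee \eqref{eq:goal} can be achieved with probability at least $1-\delta$ from $O(k\log(N/\delta))$ Fourier samples
\begin{enumerate}
\item non-adaptively, in time $(k/\delta)^{O(\log\log(k/\delta))}\poly(\log N)\log(1/\zeta)$;
\item adaptively, in time $\poly(k,\log N,1/\delta)\log(1/\zeta)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\eta=\delta/(4k\Lambda)$. We modify line~\ref{l:est} in the rounds with $B_\ell\ge1$. We first compute a list for the residual $z=x-\chi$. We then evaluate $u_j$ only for $j$ in the list or in $\supp\chi$, and set the other entries to zero. Since $\chi$ and $\tilde x$ are always $2k$-sparse, all other steps can be carried out by direct summation in time $\poly(k,\log(N/\delta))$ per round.

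For the first claim the list comes from Lemma~\ref{lm:nonadaptive} with $\kappa=48^2k$, and the same sample positions are used in every round. For the second claim it comes from Lemma~\ref{lm:adaptive}, applied to $f=(4/\nu_\ell)\clip_{B_\ell\nu_\ell}(Az)$ with $B$ the power of two in $[24B_\ell,48B_\ell)$. Since $\sum_\ell B_\ell\le\Lambda$ over these calls, both versions take $O(k\log N)$ additional samples. The time bounds follow from the two lemmas.

For correctness, fix $\Phi_1,\Phi_2,\Omega_3$ for which the \emph{unmodified} algorithm satisfies the event of Lemma~\ref{lm:success}. Its residuals are then fixed vectors, independent of the randomness used to compute the lists. In that run, consider a round $\ell\le\ell^*$ with $B_\ell\ge1$, and an index $j\in L\setminus\supp\chi^{(\ell-1)}$. There are at most $2k\Lambda$ such pairs $(\ell,j)$.

For each pair we have $|z_j|=|x_j|>\nu_\ell$ and $\|z\|_2\le48\sqrt k\nu_\ell$, so Lemma~\ref{lm:nonadaptive} applies. We also have $|f|\le4B_\ell$, and Lemma~\ref{lm:est} gives $\E|f|^2\le24B_\ell$ and $|\E f\ov{\phi_j}|\ge4\cdot\frac58\ge2$. So Lemma~\ref{lm:adaptive} applies too. In either version, with probability at least $1-\delta/2$ every such $j$ appears in the list for its round.

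On this event, by induction on $\ell$, the modified and unmodified runs have the same $L$, $\tilde x$ and $\chi$ through round $\ell^*$. The proof of Theorem~\ref{thm:main} uses only line~\ref{l:check} for the later rounds, so it applies unchanged.
\end{proof}

\section{Lower bound}\label{sec:lb}

The hard instance is a spike in Gaussian noise, as in \cite{PW,HIKP}. The use of Gaussian measures for lower bounds in the maximum norm goes back at least to \cite{Hei}.

\begin{theorem}
Consider the Fourier case with $N\ge16$, $1\le k\le N$, $\delta\in(0,1/4]$ and $0\le\zeta\le1/(10\sqrt k)$. Suppose that a possibly adaptive algorithm reads at most $M$ samples and, for every $x$, achieves \eqref{eq:goal} with probability at least $1-\delta$. Then $M\ge\frac1{1600}\min\{N,k\ln(N/\delta)\}$.
\end{theorem}
\begin{proof}
Let $\lambda=\ln(N/\delta)$ and $b^2=2(N/k+\lambda)$. Let $g$ have independent standard complex Gaussian entries, so that each $|g_i|^2$ is exponential with mean $1$. Then
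\[
\prob[\|g\|_\infty>b]\le Ne^{-2\lambda}\quad\text{and}\quad\prob[\|g\|_2^2>kb^2]\le e^{-N-\lambda}\,\E e^{\|g\|_2^2/2}=2^Ne^{-N-\lambda}.
\]
The two probabilities sum to at most $\delta$.

Let $P_0$ be the law of the execution on $x=g$. Let $P_j$ be its law on $x=g+10b\,\mathbf e_j$, where $\mathbf e_1,\dots,\mathbf e_N$ is the standard basis. Under each of these laws, with probability at least $1-2\delta$ we have $\|g\|_\infty\le b$ and $\|x-\tilde x\|_\infty\le2b$. Let $E_j$ be the event that $j$ is the only index with $|\tilde x_j|>5b$. These events are disjoint, $P_j(E_j)\ge1/2$, and $\sum_jP_0(E_j)\le2\delta$. Choose $j$ with $P_0(E_j)\le2\delta/N$. By the data processing inequality,
\[
\mathrm{KL}(P_j\|P_0)\ge\tfrac12\ln\frac N{2\delta}-\ln2\ge\frac\lambda4 ,
\]
where we used $N/\delta\ge64$.

The entries of $Ag$ are independent complex Gaussians of variance $N$, and the spike shifts each of them by a number of modulus $10b$. Whatever the history, a new sample adds $100b^2/N$ to the divergence, and a repeated sample adds nothing. The chain rule gives $200M(1/k+\lambda/N)\ge\lambda/4$, which implies the claim.
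\end{proof}

\begin{thebibliography}{BLLMR19}\small
\bibitem[AGS03]{AGS} A.~Akavia, S.~Goldwasser, S.~Safra. Proving hard-core predicates using list decoding. FOCS, 2003.
\bibitem[AZKK19]{AZKK} A.~Amrollahi, A.~Zandieh, M.~Kapralov, A.~Krause. Efficiently learning Fourier sparse set functions. NeurIPS, 2019.
\bibitem[BIK26]{BIK} W.~Burstein, A.~Iosevich, B.~Krause. Fourier ratio and restricted isometry via entropic descent. arXiv:2609.22568, 2026.
\bibitem[BJK15]{BJK} K.~Bhatia, P.~Jain, P.~Kar. Robust regression via hard thresholding. NIPS, 2015.
\bibitem[BLLMR19]{BLLMR} J.~B\l asiok, P.~Lopatto, K.~Luh, J.~Marcinek, S.~Rao. An improved lower bound for sparse reconstruction from subsampled Hadamard matrices. FOCS, 2019.
\bibitem[CL26]{CL} M.~Cheraghchi, J.~Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334, 2026.
\bibitem[CP11]{CP} E.~Cand\`es, Y.~Plan. A probabilistic and RIPless theory of compressed sensing. IEEE Trans.\ Inf.\ Theory, 2011.
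\bibitem[DIPW10]{DIPW} K.~Do Ba, P.~Indyk, E.~Price, D.~Woodruff. Lower bounds for sparse recovery. SODA, 2010.
\bibitem[GL89]{GL} O.~Goldreich, L.~Levin. A hard-core predicate for all one-way functions. STOC, 1989.
\bibitem[Gol01]{Gol} O.~Goldreich. \emph{Foundations of Cryptography: Basic Tools}. Cambridge University Press, 2001.
\bibitem[Hei92]{Hei} S.~Heinrich. Lower bounds for the complexity of Monte Carlo function approximation. J.~Complexity, 1992.
\bibitem[HIKP12]{HIKP} H.~Hassanieh, P.~Indyk, D.~Katabi, E.~Price. Nearly optimal sparse Fourier transform. STOC, 2012.
\bibitem[HR16]{HR} I.~Haviv, O.~Regev. The restricted isometry property of subsampled Fourier matrices. SODA, 2016.
\bibitem[IK14]{IK} P.~Indyk, M.~Kapralov. Sample-optimal Fourier sampling in any constant dimension. FOCS, 2014. arXiv:1403.5804.
\bibitem[Kap16]{K16} M.~Kapralov. Sparse Fourier transform in any constant dimension with nearly-optimal sample complexity in sublinear time. STOC, 2016.
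\bibitem[Kap17]{K17} M.~Kapralov. Sample efficient estimation and recovery in sparse FFT via isolation on average. FOCS, 2017.
\bibitem[KM93]{KM} E.~Kushilevitz, Y.~Mansour. Learning decision trees using the Fourier spectrum. SIAM J.~Comput., 1993.
\bibitem[Lep91]{Lep} O.~Lepski. On a problem of adaptive estimation in Gaussian white noise. Theory Probab.\ Appl., 1991.
\bibitem[NSW19]{NSW} V.~Nakos, Z.~Song, Z.~Wang. (Nearly) sample-optimal sparse Fourier transform in any dimension; RIPless and filterless. FOCS, 2019.
\bibitem[PW11]{PW} E.~Price, D.~Woodruff. $(1+\epsilon)$-approximate sparse recovery. FOCS, 2011.
\bibitem[SBA20]{SBA} E.~M.~Saad, G.~Blanchard, S.~Arlot. Online orthogonal matching pursuit. arXiv:2011.11117, 2020.
\bibitem[Tro12]{Tropp} J.~Tropp. User-friendly tail bounds for sums of random matrices. Found.\ Comput.\ Math., 2012.
\end{thebibliography}

\appendix
\section{Omitted proofs}\label{app}

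\begin{proof}[Proof of Lemma~\ref{lm:trim}]
Let $f=Az$, and assume $z\ne0$. For $\tau>0$ let $X=\sum_{t\in\Omega}\min\{1,|f_t|^2/\tau^2\}$.

For the first claim take $\tau^2=2m\|z\|_2^2/q$. Then $\E X\le q/2$, so $X<q$ except with probability $e^{-q/6}$. In that case fewer than $q$ samples have $|f_t|\ge\tau$, and the squared magnitudes of the others sum to at most $q\tau^2=2m\|z\|_2^2$.

For the second claim let $\tau$ be the $(\lfloor N/\Lambda\rfloor+1)$-th largest magnitude in $f$. If $\tau=0$ then $V(z)=0$. Otherwise $\E X\ge m/\Lambda=4q$ and $\tau^2\E X\ge mV(z)^2$. Except with probability $e^{-q/2}$ we have $X\ge\E X/2$, and then
\[
m\err_q(\Phi z)^2\ge\tau^2(X-q)\ge\tau^2\E X/4\ge mV(z)^2/4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:est}]
Let $f=Az$, and let $J$ index its $\lfloor N/\Lambda\rfloor$ largest entries. Then $\E_t[|f_t|^2\mathbf 1_{t\notin J}]=V(z)^2$. By Cauchy--Schwarz,
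\[
K\,\E_t[|f_t|\mathbf 1_{t\in J}]\le K\|z\|_2/\sqrt\Lambda=\beta\|z\|_2/\sqrt k .
\]
The first inequality of the lemma now follows from \eqref{eq:inv}. Under the further hypotheses, the displayed quantity is at most $48\beta\nu\le\nu/4$. If $B=0$, then $KV(z)\le10K\sigma<\nu/2$, so $\|z\|_\infty\le\nu$.

Let $B\ge1$ and $\tau=B\nu/K$. Since $(20K\sigma/\nu)^2\le2B$, we have $K^2V(z)^2\le B\nu^2/2$. Therefore
\[
K^2\E_t|g_t|^2\le K^2V(z)^2+B^2\nu^2/\Lambda\le\tfrac32B\nu^2 .
\]
We have $|f_t-g_t|\le\min\{|f_t|,|f_t|^2/(4\tau)\}$. Using the first bound on $J$ and the second off $J$,
\[
\big|\E_t[\ov{A_{tj}}g_t]-z_j\big|\le\nu/4+KV(z)^2/(4\tau)\le\tfrac38\nu .
\]
Apply Bernstein's inequality to the real and imaginary parts of $\ov{A_{tj}}g_t$, with $n=qB$, $v=\frac32B\nu^2$, $M=2B\nu$ and $a=\nu/3$. Each of the $2N$ averages deviates by more than $\nu/3$ with probability at most $2e^{-q/31}$. If none does, every coordinate has error at most $(\frac38+\frac{\sqrt2}3)\nu<\nu$.
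\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:l2}]
We may assume $\lceil5k/\epsilon\rceil\le N$, since otherwise we read all samples, compute $x$ and keep its $k$ largest entries. Apply Theorem~\ref{thm:main} with sparsity $\lceil5k/\epsilon\rceil$ and precision $\zeta/\sqrt{10k}$. Then $\Delta=\|x-\tilde x\|_\infty$ satisfies $10k\Delta^2\le2\epsilon\err_k(x)^2+\zeta^2\|x\|_2^2$.

Let $P$ index the $2k$ largest entries of $\tilde x$, and output $x'=\tilde x_P$. Let $U$ index the $k$ largest entries of $x$. Put $h=|U\setminus P|\le k$ and $b=\min_{i\in P\setminus U}|x_i|$. Then $|P\setminus U|=k+h$, and $|x_i|\le b+2\Delta$ for all $i\in U\setminus P$. Hence
\[
\|x_{U\setminus P}\|_2^2-\|x_{P\setminus U}\|_2^2\le h(b+2\Delta)^2-(k+h)b^2\le k(4b\Delta+4\Delta^2-b^2)\le8k\Delta^2 .
\]
It follows that $\|x-x'\|_2^2\le2k\Delta^2+\|x_{\bar P}\|_2^2\le\err_k(x)^2+10k\Delta^2$. Taking square roots gives the claim.
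\end{proof}

\end{document}
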